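# Blow-up without symmetry and the optimal logarithmic rate for the intercritical inhomogeneous NLS with inverse-square potential

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We consider
$$i\partial_tu+\Delta u-a|x|^{-2}u+|x|^{-b}|u|^{2\sigma}u=0,\qquad x\in\mathbb R^N,\tag{1}$$
and assume throughout that
$$N\ge3,\qquad a>-\tfrac{(N-2)^2}{4},\qquad 0\le b<2,\qquad \tfrac{2-b}{N}<\sigma<\tfrac{2-b}{N-2}.$$
The critical exponents are $s_c=\frac N2-\frac{2-b}{2\sigma}\in(0,1)$ and $p_c=\frac{2N\sigma}{2-b}$. The energy is
$$E=\frac Q2-\frac{P}{2\sigma+2},\qquad Q=\int|\nabla u|^2+a\frac{|u|^2}{|x|^2},\qquad P=\int|x|^{-b}|u|^{2\sigma+2}.$$

### Previous results

Merle and Raphaël [MR] treated radial solutions with $a=b=0$. They proved that $E\le0$ forces finite-time blow-up, and that $\|u(t)\|_{p_c}\ge|\log(T-t)|^\gamma$ near a blow-up time $T$, for an unspecified $\gamma>0$.

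Cardoso and Farah [CF1, CF2] obtained versions for $a=0$, $b>0$, assuming radial symmetry or $\sigma<2/N$; see also Bai and Li [BL]. Campos, Cardoso and Farah [CCF] proved both statements for $N=3$, $a>0$, $0<b<3/2$, assuming radial symmetry or $\sigma<2/3$.

For $a=b=0$, Yang [Y] and Liu and Yang [LY] recently proved finite-time blow-up for nonradial $H^1$ data on the blow-up side of the ground-state threshold, including $E\le 0$. Their method requires $s_c\le1/2$, that is, $\sigma\le2/(N-1)$.

### New results

A *solution* on an interval $I$ is a distributional solution $u\in C(I;\dot H^1\cap L^{p_c})$ with constant energy and $|x|^{1-b}|u|^{2\sigma+1}\in L^2_{\rm loc}(I\times\mathbb R^N)$.

For $b>1$ the last condition follows from the Hardy and Sobolev inequalities. For $b\le1$ it follows from the Strichartz bound $u\in L^{2(N+2)/(N-2)}_{\rm loc}$. Thus the class contains the $\dot H_a^{s_c}\cap\dot H_a^1$ solutions of [CCF] and the usual $H^1$ solutions of NLS. We prove no new local existence theorem; our results apply to every solution in this class.

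**Theorem A.** *There is no nonzero solution on $[0,\infty)$ with $E\le0$.*

**Theorem B.** *There is $c=c(N,a,b,\sigma)>0$ with the following property. If $u$ is a solution on $[0,T)$, $T<\infty$, and $\|\nabla u(t)\|_2$ is unbounded, then for all $t$ close to $T$,*
$$\|u(t)\|_{L^{p_c}}\ge c\,|\log(T-t)|^{1/p_c},\qquad \|u(t)\|_{\dot H^{s_c}}\ge c\,|\log(T-t)|^{1/2}.$$

These theorems remove the hypothesis "radial or $\sigma<2/3$" from both blow-up theorems of [CCF], and they identify the power of the logarithm. To our knowledge, these powers are new even for radial NLS, and the divergence of the critical norm is new for the nonradial 3D cubic NLS.

The powers cannot be increased in general. For $a=b=0$, Li [Li] constructs $H^1$ solutions with exactly these two rates whenever a suitable self-similar profile exists. Such profiles exist for small $s_c$ [BMR] and for the 3D cubic equation [DS].

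The method also passes the barrier $s_c=1/2$ for positive energies. Put $\mathcal V_x=4Q-\frac{2(N\sigma+b)}{\sigma+1}P$.

**Theorem C.** *Let $\sigma>2/(N-1)$. There is no solution $u\in C([0,\infty);H^1)$ with $\sup_t\mathcal V_x(u(t))<0$.*

*In particular, let $a=b=0$ and $1/2<s_c<1$. Let $W$ be the ground state and $\gamma=(1-s_c)/s_c$. If $u_0\in H^1$ satisfies*
$$\|u_0\|_2^{2\gamma}E(u_0)<\|W\|_2^{2\gamma}E(W),\qquad \|u_0\|_2^{\gamma}\|\nabla u_0\|_2>\|W\|_2^{\gamma}\|\nabla W\|_2,$$
*then the solution blows up in finite time.*

Together with [Y, LY], this proves the strong conjecture of Holmer and Roudenko [HR], in its general intercritical form, for all $N\ge3$.

### Method

Theorems A and B follow from one small-data estimate, Proposition 4. As in [MR], we rescale and run the solution backwards from a time near blow-up. The estimate then shows that *every* scale above $\sqrt{T-t}$, up to a fixed one, contributes a fixed amount to the critical norm.

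For $\sigma\le2/(N-1)$ we prove the estimate by localizing Yang's multiplier. The main new ingredient is the multiplier for $\sigma>2/(N-1)$. It is assembled from coarse to fine scales by a feedback rule, in the spirit of Blackwell's approachability theorem [B]. Its time derivative has a favourable sign for the same reason as in interaction Morawetz estimates [PV].

## 2. Preliminaries

Unless indicated otherwise, constants depend only on $N,a,b,\sigma$. Write
$$\rho=|u|^2,\qquad J=2\operatorname{Im}(\bar u\nabla u),\qquad \Gamma=\|\nabla u\|_2^2+P.$$
Then $\partial_t\rho+\operatorname{div}J=0$, and $Q\sim\|\nabla u\|_2^2$ by Hardy's inequality. The scaling $u_R(t,x)=R^{N/p_c}u(R^2t,Rx)$ multiplies $E$ and $\Gamma$ by $R^{2-2s_c}$.

Fix $p$ with
$$p_c<p<\frac{N(2\sigma+2)}{N-b}<\frac{2N}{N-2},\qquad\text{and put}\quad s_p=\frac N2-\frac Np\in(s_c,1).$$
Let $k=c_N\langle x\rangle^{-N-1}$ have integral one, and set
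$$k_r=r^{-N}k(\cdot/r),\qquad \rho_r=k_r*\rho,\qquad \mu=\|\rho_1\|_{p/2}.$$
For $n\in\mathbb Z^N$ let $\square_n=n+(-1,1)^N$, $m_n=\int_{\square_n}\rho$ and $e_n=\int_{\square_n}|\nabla u|^2$. The Young and Hölder inequalities give
$$\begin{gathered}\|\rho_1\|_\infty\lesssim\mu\sim\|(m_n)\|_{\ell^{p/2}}\lesssim\|u\|^2_{L^2+L^p},\qquad \int\langle x\rangle^{-2}\rho\lesssim\mu,\\ \sum_n\langle n\rangle^{-b}m_n^{\sigma+1}\lesssim\int\langle x\rangle^{-b}\rho_1^{\sigma+1}\lesssim\mu^{\sigma+1}.\end{gathered}\tag{2}$$

**Lemma 1 (virial identity).** *If $X\in C_c^\infty(\mathbb R^N;\mathbb R^N)$ and $X(0)=0$, then $\frac d{dt}\int X\cdot J=\mathcal V_X$, where*
$$\begin{aligned}\mathcal V_X={}&4\operatorname{Re}\int\partial_jX_k\,\partial_ju\,\partial_k\bar u+\int\nabla\operatorname{div}X\cdot\nabla\rho+4a\int\frac{x\cdot X}{|x|^4}\rho\\&-\frac2{\sigma+1}\int\Big(\sigma\operatorname{div}X+b\frac{x\cdot X}{|x|^2}\Big)|x|^{-b}\rho^{\sigma+1}.\end{aligned}$$

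*Proof.* The computation is standard; we justify it in our class. Let $T_s$ be the unitary group generated by $\mathcal A=X\cdot\nabla+\frac12\operatorname{div}X$, and put $\mathcal A_s=(T_s-T_{-s})/2s$. With $F=|x|^{-b}|u|^{2\sigma}u$,
$$\frac d{dt}\,2\operatorname{Im}\int\bar u\,\mathcal A_su=4\operatorname{Re}Q(u,\mathcal A_su)-4\operatorname{Re}\int\bar F\mathcal A_su.$$
The flow of $X$ fixes the origin. A change of variables therefore gives $Q(T_s\cdot,T_s\cdot)=Q+sQ'+O(s^2)$ as bounded forms on $\dot H^1$. Hence the first term tends to $2Q'(u,u)$ as $s\to0$, and this is the first line of $\mathcal V_X$.

Moreover $|x|^{-1}\mathcal A_su\to|x|^{-1}\mathcal Au$ in $L^2$, while $|x|F\in L^2_{\rm loc}$. So the second term converges after integration in time. Integration by parts identifies its limit as the second line. ∎

The next lemma uses the energy method, as in [C].

**Lemma 2.** *If $\Gamma(t_1)\le R^{2s_c-2}$, then $\Gamma(t)\le CR^{2s_c-2}$ for $t\in I$ with $|t-t_1|\le cR^2$. In particular, a nonzero solution has $\Gamma(t)>0$ for all $t$.*

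*Proof.* Scale to $R=1$, and let $\mathcal E=\dot H^1\cap L^{2\sigma+2}(|x|^{-b}dx)$. As long as $P\le2$, energy conservation bounds $u$ in $\mathcal E$, and (1) bounds $\partial_tu$ in $\mathcal E^*$.

Let $v=u(t)-u(t_1)$. Pairing $v$ with spatial truncations of itself gives $\|v\|_2^2\lesssim\|v\|_{\mathcal E^*}\|v\|_{\mathcal E}\lesssim|t-t_1|$. The Caffarelli–Kohn–Nirenberg inequality
$$P(v)\lesssim\|v\|_2^{2\sigma(1-s_c)}\|\nabla v\|_2^{2+2\sigma s_c}$$
then gives $P(u(t))\le3/2$ for $|t-t_1|\le c$. Conclude by continuity. ∎

We now isolate the origin. For $\varepsilon\in(0,1)$, fix a smooth radial $\zeta_0$ with values in $[0,1]$ such that $\zeta_0=0$ for $|x|\le1$, $\zeta_0=1$ for large $|x|$, and $|x||\nabla\zeta_0|\le\varepsilon$. For $0<\ell\le1$ put
$$\zeta=\zeta_0(\cdot/\ell),\qquad X_0=(1-\zeta^2)x.$$
Define $\kappa\in(2,N\sigma+b]$ by
$$\kappa=\begin{cases}N\sigma+b,&\sigma\le2/N,\\N\sigma,&2/N<\sigma\le2/(N-1),\\(N-1)\sigma,&\sigma>2/(N-1).\end{cases}$$
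We shall add to $X_0$ a field $Y$ satisfying, for some function $D\ge0$,
$$Y=0\text{ on }\{|x|\le\ell\},\quad|Y|\le\varepsilon\ell,\quad\nabla Y\le(\zeta^2+\varepsilon)I,\quad\sigma\operatorname{div}Y\ge\kappa\zeta^2-\varepsilon-D.\tag{3}$$
Matrix inequalities refer to symmetric parts. Put
$$\mathcal R=\int\nabla\operatorname{div}Y\cdot\nabla\rho+2\int D|x|^{-b}\rho^{\sigma+1}.$$

**Lemma 3.** *There are $c_0,\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$, condition (3) implies*
$$\mathcal V_{X_0+Y}\le-2c_0\Gamma+CE_++C_\varepsilon\ell^{-2}\mu+\mathcal R.$$

*Proof.* We have $\nabla X_0=(1-\zeta^2)I+O(\varepsilon)$ and $x\cdot(X_0+Y)/|x|^2=1-\zeta^2+O(\varepsilon)$. By (2),
$$\int\rho\,|\Delta\operatorname{div}X_0|+\int\zeta^2|x|^{-2}\rho\le C_\varepsilon\ell^{-2}\mu.$$
Therefore
$$\mathcal V_{X_0+Y}\le4Q-\frac2{\sigma+1}\int\big[(N\sigma+b)(1-\zeta^2)+\kappa\zeta^2\big]|x|^{-b}\rho^{\sigma+1}+C\varepsilon\Gamma+C_\varepsilon\ell^{-2}\mu+\mathcal R.\tag{4}$$
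The bracket is at least $\kappa>2$, and
$$4Q-\frac{2\kappa}{\sigma+1}P=(2\kappa+4)E-(\kappa-2)\Big(Q+\frac P{\sigma+1}\Big).$$
The claim follows for small $\varepsilon$. ∎

## 3. The main estimate and the proofs of Theorems A and B

**Proposition 4.** *There are $T_0\in(0,1]$ and $\eta_0,C>0$ such that every solution on $[0,T_0]$ with*
$$\eta:=\|u(0)\|_{L^2+L^p}+E_+^{1/2}\le\eta_0$$
*satisfies $\sup_{[0,T_0]}\mu+\inf_{[0,T_0]}\Gamma\le C\eta^2$.*

This is proved in Sections 4 and 5.

*Proof of Theorem A.* Suppose such a solution exists. Since $L^{p_c}\subset L^2+L^p$ and $L^2\cap L^{p_c}$ is dense in $L^{p_c}$, we have $\eta(R):=\|u_R(0)\|_{L^2+L^p}\to0$ as $R\to\infty$.

For large $R$, Proposition 4 gives $t\le T_0R^2$ with $\Gamma(t)\le R^{2s_c-2}$. Write $\Gamma(t)=S^{2s_c-2}$ with $S\ge R$, and let $f=u_S(t/S^2)$. Then $\Gamma(f)=1$ and $E(f)\le0$, so $P(f)\ge c$.

Proposition 4 applied to $u_S$ gives $\mu(f)\lesssim\eta(S)^2\to0$. The Gagliardo–Nirenberg inequality on the cubes $\square_n$ yields
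$$\|f\|_p^2\lesssim\mu(f)^{1-s_p}(1+\mu(f))^{s_p}\to0.$$
Hence $f\to0$ in $L^r$ for $p\le r<\frac{2N}{N-2}$. This interval contains $\frac{N(2\sigma+2)}{N-b}$ in its interior. Hölder's inequality inside and outside the unit ball gives $P(f)\to0$, a contradiction. ∎

*Proof of Theorem B.* By Lemma 2, $\Gamma(t)\ge c(T-t)^{s_c-1}$. Let $t\ge T/2$ and $\sqrt{T-t}\le R\le R_0$, where $R_0^2\le T/2$. The function
$$(s,x)\mapsto R^{N/p_c}\,\bar u(t-R^2s,Rx)$$
is a solution on $[0,1]$. It has energy $R^{2-2s_c}E$ and satisfies $\Gamma\ge c$ throughout.

Write $f=u(t)$ and $f_R=R^{N/p_c}f(R\,\cdot)$. If $R_0$ is small in terms of $E$, Proposition 4 forces
$$\|f_R\|_{L^2+L^p}\ge c\qquad\text{for all }\ \sqrt{T-t}\le R\le R_0.$$
Splitting $f_R$ at height one, or at frequency one, we obtain
$$\int\min(|f_R|^2,|f_R|^p)\,dx\ge c,\qquad\int\min(1,|\xi|^{2s_p})|\widehat{f_R}|^2\,d\xi\ge c.$$
By Fubini's theorem, the integrals of the left sides against $dR/R$ on $(0,\infty)$ equal $C\|f\|_{p_c}^{p_c}$ and $C\|f\|_{\dot H^{s_c}}^2$. Both are therefore at least $c\log(R_0/\sqrt{T-t})$. ∎

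## 4. The range $\sigma>2/(N-1)$

Fix $\alpha\in(2s_p,2)$. Since $2s_p>2s_c\ge N-2/\sigma>1$, we have
$$1<\alpha<2,\qquad 1<N-\alpha<2/\sigma.$$
Put $\theta(x,r)=r^{N-\alpha}\rho_r(x)$. The time variable is suppressed.

### 4.1. The multiplier

**Proposition 5.** *There is $q\ge2$ with the following property. Let $\varepsilon\in(0,1)$, $\ell\in(0,1]$, and let $u$ be a nonzero solution. For every small $r_0>0$ there are a field $Y(t,x)$ and a function $0\le D\le\kappa\zeta^2$ satisfying (3) and the following.*

*(a) $\frac d{dt}\int Y\cdot J=\int\partial_tY\cdot J+\mathcal V_Y$ in the integrated sense, and*
$$\int\partial_tY\cdot J+\int\nabla\operatorname{div}Y\cdot\nabla\rho\le\varepsilon\Gamma.$$

*(b) $|Y(x)|\le\int_0^\ell\min(1,\theta(x,r))\,dr$.*

*(c) At each time with $\mu\le1$,*
$$\lim_{r_0\to0}\int D|x|^{-b}\rho^{\sigma+1}\le\varepsilon\Gamma+C_\varepsilon\ell^{-q}\mu.$$

*Proof.* As $r$ decreases we run a scalar clock $\omega(x,r)$ and build a matrix $H(x,r)$, which will approximate $\nabla Y$ away from the origin. A feedback rule keeps $H\le\omega I$ and $\operatorname{tr}H\ge(N-1)\omega$, up to small errors. The clock reaches one wherever the mass is strongly concentrated.

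**Step 1. A maximal function.** Let
$$g(x)=\sup_{r>0}\frac{\int_{B(x,r)}|u||\nabla u|}{\int_{B(x,r)}\rho}.$$
This is the centered maximal function of $|\nabla u|/|u|$ for the measure $\rho\,dx$. By the Besicovitch maximal theorem, and because $k$ is radially decreasing,
$$\int g^2\rho\lesssim\Gamma,\qquad\int g\,(|J|+|\nabla\rho|)\lesssim\Gamma,\qquad k_r*|J|\le2g\rho_r.\tag{5}$$
For $\rho\,dx$-almost every $x$ we have $0<g(x)<\infty$ and
$$\rho(x)+\rho_r(x)\lesssim\rho_{r'}(x)\qquad(0<r\le r'\le1/g(x)).\tag{6}$$
Indeed, the average $v(s)$ of $\rho$ on $B(x,s)$ satisfies $|v'|\le2gv$, so $v(s)\le e^2v(r')$ for $s\le r'$. This controls $\rho(x)$ and the contribution of $B(x,r')$ to $\rho_r(x)$. For $|z|\ge r'$, use $k_r(z)\lesssim k_{r'}(z)$.

**Step 2. The feedback rule.** For a symmetric matrix $H$ and $\omega\in\mathbb R$, let
$$\Psi(H,\omega)=\tfrac12|(H-\omega I)_+|^2+\tfrac12h^2,\qquad h=((N-1)\omega-\operatorname{tr}H)_+,$$
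with the Hilbert–Schmidt norm. This function is $C^1$, and
$$\tau:=\partial_H\Psi=(H-\omega I)_+-hI,\qquad\partial_\omega\Psi=(N-1)h-\operatorname{tr}(H-\omega I)_+.$$
If $\partial_\omega\Psi>0$, then $\tau$ has at least two negative eigenvalues $\tau_1,\tau_2$. Otherwise $(H-\omega I)_+$ would have $N-1$ eigenvalues at least $h$.

In an eigenbasis of such a $\tau$, take
$$A=\operatorname{diag}\Big(\frac{1-\delta}{|\tau_1|},\frac{1-\delta}{|\tau_2|},\delta,\dots,\delta\Big).$$
Since $\alpha<2$, for small $\delta>0$ we have $\tau>-A^{-1}$ and $\operatorname{tr}(\tau A)<-\alpha$.

The set $S=\{0\le\omega\le2,\ \Psi\le1\}$ is compact. Let $\Lambda=\max_S|\partial_\omega\Psi|$, which depends only on $N$. Let $\nu>0$ be small in terms of $\varepsilon$. Cover the compact set
$$S'=S\cap\{\omega\le1,\ \partial_\omega\Psi\ge\nu\}$$
by finitely many open sets $O_i\subset\{\omega<1+\nu\}$, with matrices $A_i>0$ and numbers $\gamma_i>0$ such that
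$$\tau\ge-A_i^{-1},\qquad\operatorname{tr}(\tau A_i)\le-\alpha-\gamma_i\qquad\text{on }O_i.$$

Define
$$G_i(z)=e^{-\langle A_iz,z\rangle/2},\qquad\theta_i(x,r)=r^{-\alpha}\int G_i\Big(\frac{x-y}r\Big)\rho(y)\,dy,\qquad\varphi_i=-r^2\theta_i.$$
For $(H,\omega)\in O_i$, writing $z=(x-y)/r$, we find
$$\begin{aligned}\operatorname{tr}(\tau\nabla^2\varphi_i)&=r^{-\alpha}\int\big[\operatorname{tr}(\tau A_i)-\langle\tau A_iz,A_iz\rangle\big]G_i(z)\rho(y)\,dy\\&\le r^{-\alpha}\int\big[\langle A_iz,z\rangle-\alpha-\gamma_i\big]G_i(z)\rho(y)\,dy=r\partial_r\theta_i-\gamma_i\theta_i.\end{aligned}$$
Also $-\alpha k-z\cdot\nabla k\ge k$ outside a ball, so $\theta\le r\partial_r\theta+C_i\theta_i$. Put $\gamma_i'=\gamma_i/C_i$ and $\vartheta_i=\theta_i+\gamma_i'\theta$. Then $0\le\vartheta_i\le C\theta$, and
$$\operatorname{tr}(\tau\nabla^2\varphi_i)\le r\partial_r\vartheta_i-\gamma_i'\theta\qquad\text{for }(H,\omega)\in O_i.\tag{7}$$
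Finally choose real $\chi_i\in C_c^\infty(O_i)$ with $\sum_i\gamma_i'\chi_i^2\ge\Lambda$ on $S'$. Thus
$$\partial_\omega\Psi-\sum_i\gamma_i'\chi_i^2\le\nu+\Lambda\mathbf 1_{\omega>1}\qquad\text{on }S.\tag{8}$$

**Step 3. Definition of $Y$.** Let $K\ge1$ be large. In Steps 3–6, $C$ may depend on the choices in Step 2, but not on $K,\ell,r_0,u$. Set
$$U(x,r)=1+\int_r^\infty\theta(x,s)\frac{ds}s,\qquad\lambda(x,r)=\frac{K^{-N-1}}{U(x,Kr)},\qquad w=\lambda\theta.$$
For $s\ge1$ we have $\theta\lesssim\mu s^{2s_p-\alpha}$, so $U$ is finite. Note that $\lambda$ is increasing in $r$.

Since $r^\alpha\theta$ is increasing in $r$, we have $\theta(r)\le2U(r)$ and $\theta(r)\le2K^\alpha U(Kr)$. If $Kr\le1/g$, then (6) gives the better bound
$$\theta(r)\lesssim(rg)^{N-\alpha}\theta(1/g)\lesssim(rg)^{N-\alpha}U(Kr).$$
Together these imply
$$w\le\frac CK\min\{1,(rg)^{N-\alpha}\}.\tag{9}$$

For each $(t,x)$ solve the following system for $0<r\le\ell/K$, with $(H,\omega)=(0,0)$ at $r=\ell/K$:
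$$-r\partial_r\omega=w,\qquad-r\partial_rH=\lambda\sum_i\chi_i(H,\omega)^2\,\nabla^2\varphi_i.\tag{10}$$
The solution exists for all such $r$, because the $\chi_i$ are smooth and compactly supported. Put $\beta_i=\zeta\sqrt\lambda\,\chi_i(H,\omega)$ and
$$Y=\sum_i\int_{r_0}^{\ell/K}\beta_i^2\,\nabla\varphi_i\,\frac{dr}r,\qquad D=\kappa\zeta^2\,\mathbf 1_{\{\omega(x,r_0)<1\}}.$$
We repeatedly use that $\beta_i=0$ when $\omega\ge1+\nu$, and that
$$\int_0^{\ell/K}w\,\mathbf 1_{\omega\le2}\,\frac{dr}r\le2.\tag{11}$$

**Step 4. The feedback keeps $\Psi$ small.** As long as $\omega\le1+\nu$ and $\Psi\le1$, equations (7), (8) and (10) give
$$-r\partial_r\Psi(H,\omega)\le w(\nu+\Lambda\mathbf 1_{\omega>1})+\sum_i\lambda\chi_i^2\,r\partial_r\vartheta_i.$$
Integrate the last term by parts. Since $\partial_r\lambda\ge0$, $0\le\lambda\vartheta_i\le Cw$ and $|r\partial_r\chi_i^2|\le Cw$,
$$\int_r^{\ell/K}\lambda\chi_i^2\,\partial_s\vartheta_i\,ds\le C\sup w+C\int_r^{\ell/K}w^2\frac{ds}s\le\frac CK.$$
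Hence $\Psi\le(\Lambda+3)\nu<1$ for large $K$. By continuity this bound holds as long as $\omega\le1+\nu$, and afterwards $H$ is constant. So, for all $r$,
$$H\le(1+C_N\sqrt\nu)I,\qquad\operatorname{tr}H\ge(N-1)\min(\omega,1)-C_N\sqrt\nu,\tag{12}$$
where $C_N$ depends only on $N$.

**Step 5. Space derivatives.** All derivatives of $k$ and $G_i$ are bounded by multiples of $k$. By the continuity equation and (5),
$$|\nabla^j\theta|+|\nabla^j\theta_i|\le Cr^{-j}\theta,\qquad|\partial_t\nabla^j\theta|+|\partial_t\nabla^j\theta_i|\le Cgr^{-j-1}\theta\qquad(j\le4).$$
It follows that $|\nabla^j\lambda|\le C(Kr)^{-j}\lambda$ and $|\partial_t\lambda|\le Cg(Kr)^{-1}\lambda$.

Thus the coefficients $w$ and $\lambda\nabla^2\varphi_i$ in (10) have $j$-th space derivatives $O(wr^{-j})$ and time derivative $O(wg/r)$. Differentiate (10) and apply Gronwall's inequality. The Gronwall factor is bounded by (11), and $\int_r^{\ell/K}ws^{-j}\,ds/s\le CK^{-1}r^{-j}$ for $j=1,2$. On $\{\omega\le2\}$ we obtain
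$$r^j|\nabla^j(H,\omega)|\le C/K\quad(j=1,2),\qquad r|\partial_t(H,\omega)|\le Cg/K.$$
Also $|\nabla^j\zeta|\le C\ell^{-j}\le C(Kr)^{-j}$. Therefore
$$|\beta_i|\le C\sqrt\lambda,\qquad r^j|\nabla^j\beta_i|\le\frac CK\sqrt\lambda\quad(j=1,2),\qquad r|\partial_t\beta_i|\le\frac CKg\sqrt\lambda,\tag{13}$$
and these quantities vanish when $\omega>2$.

Using (9), (11), (13) and $N-\alpha>1$, we get
$$|Y|\le\frac CK\int_0^\ell\min(1,\theta)\,dr,\qquad|\nabla Y-\zeta^2H(\cdot,r_0)|\le\frac CK,\qquad|\nabla^2Y|\le C\int_0^{\ell/K}\frac w{r^2}\,dr\le\frac CKg.$$
With (12), this proves (3) and (b) for small $\nu$ and large $K$. By (5), it also gives $\int|\nabla\operatorname{div}Y||\nabla\rho|\le C\Gamma/K$.

**Step 6. The time derivative.** By (5), (11) and (13), the terms of $\int\partial_tY\cdot J$ containing $\partial_t\beta_i$ total at most $C\Gamma/K$. The remaining terms are the integrals against $dr/r$ of
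$$r^{-\alpha}\iint\beta_i(x)^2\Big\langle(\nabla^2G_i)\Big(\frac{x-y}r\Big)J(y),J(x)\Big\rangle\,dy\,dx.$$
If $\beta_i(x)^2$ is replaced by $\beta_i(x)\beta_i(y)$, this expression is nonpositive. Indeed, the Fourier transform of $\nabla^2G_i$ is $-\xi\otimes\xi\,\widehat G_i\le0$. The double integral converges absolutely since $\beta_iJ\in L^{N/(N-1)}$.

By (13) and the bound on $\nabla\lambda$,
$$|\beta_i(x)-\beta_i(y)|\le\frac CK\sqrt{\lambda(x)}\,e^{C|x-y|/r}.$$
The Gaussian absorbs the exponential. So the replacement costs at most $\frac CK\int w\mathbf 1_{\omega\le2}\,g|J|\,dx$. Integrating in $r$ gives $\int\partial_tY\cdot J\le C\Gamma/K$. We now fix $K$ large, which proves the inequality in (a).

For fixed $r_0$, the field $Y$ is $C^1$ in time and smooth in space. It satisfies $|\partial_tY|\le Cg$ and $|\nabla^jY|\le C_{r_0}\rho_1\in L^N\cap L^\infty$ for $j\le2$. The identity in (a) follows from Lemma 1 by spatial truncation and dominated convergence.

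**Step 7. Where the clock does not reach one.** Assume $\mu\le1$. Constants may now depend on $K$, hence on $\varepsilon$. As $r_0\to0$, the sets $\{\omega(\cdot,r_0)<1\}$ decrease to a set $\Omega$. Since $U(Kr)\le U(r)$, on $\Omega$ we have
$$1\ge K^{-N-1}\int_0^{\ell/K}\frac{\theta}{U}\frac{dr}r=K^{-N-1}\log\frac{U(x,0)}{U(x,\ell/K)}.$$
Hence $\theta(x,r)\le2U(x,0)\le C\ell^{-\alpha}$ for every $r$.

Taking $r'=1/g$ in (6) gives $\rho\le C\ell^{-\alpha}g^{N-\alpha}$. Thus, on $\Omega\cap\{|x|\ge\ell\}$,
$$|x|^{-b}\rho^\sigma\le C\ell^{-b-\alpha\sigma}g^{\sigma(N-\alpha)}.$$
Recall that $\sigma(N-\alpha)<2$. Let $g_0=C'\ell^{-(b+\alpha\sigma)/(2-\sigma(N-\alpha))}$ with $C'$ large. By (5), the region $g\ge g_0$ contributes at most $\varepsilon\Gamma$ to (c).

Where $g<g_0$, (6) gives $\rho\lesssim\rho_{1/g_0}\le g_0^N\rho_1$. By (2), this region contributes at most $C\ell^{-q}\mu^{\sigma+1}$. This proves (c). ∎

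### 4.2. Proof of Proposition 4 for $\sigma>2/(N-1)$

Take $\varepsilon\le\min(\varepsilon_0,c_0/3)$ and let $M=\int(X_0+Y)\cdot J$. While $\mu\le1$, Lemma 3 and Proposition 5 give
$$M'\le-c_0\Gamma+CE_++C_\varepsilon\ell^{-q}\mu,\tag{14}$$
up to an error that tends to zero in $L^1_{\rm loc}(dt)$ as $r_0\to0$, by dominated convergence.

Fix $\varepsilon$, and suppose $|M|\le B\sqrt\Gamma$ uniformly in $r_0$. Test (14) against $\xi(t)^2$, with $\xi$ smooth and compactly supported, and let $r_0\to0$. By Cauchy–Schwarz,
$$\int\xi^2\Gamma\lesssim B^2\int(\xi')^2+\int\xi^2(E_++\ell^{-q}\mu).\tag{15}$$

We may assume $\eta>0$. Suppose $t\le T_0$ and $\int_0^t\sqrt\Gamma\le2\eta$. The continuity equation gives
$$|\partial_t\sqrt{\rho_r}|\lesssim r^{-1}(k_r*|\nabla u|^2)^{1/2}.$$
Decompose $u(0)$ in $L^2+L^p$ and integrate in time. On $[0,t]$, for $r\le1$, we obtain
$$\sqrt{\rho_r}\le f_1+f_2,\qquad\|f_1\|_p\lesssim\eta,\qquad\|f_2\|_2\lesssim\eta/r.$$
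For $r=1$, Young's inequality gives the same bound for $\|f_2\|_p$. Since $2<p\le6$, it follows that
$$\mu\lesssim\eta^2,\qquad\int\min(\rho_r,\rho_r^3)\lesssim\eta^2r^{-2}.\tag{16}$$
In particular $\mu\le1$ if $\eta_0$ is small.

For $r\le1$ let $r'=r^{\alpha/N}\ge r$. Then $\theta(x,r)\le\rho_{r'}(x)$. Since $\rho_{r'}$ has comparable values on balls of radius $r'$, (16) gives
$$\int\min(1,\theta(x,r))^2\rho\lesssim\int\min(1,\rho_{r'})^2\rho_{r'}\lesssim\eta^2r^{-2\alpha/N}.$$
By (b), Minkowski's inequality and $\alpha/N<2/3$, we get $\|Yu\|_2\lesssim\eta\ell^{1/3}$. Also $\|X_0u\|_2\lesssim\eta\ell$. So (15) holds with $B=C\eta\ell^{1/3}$, for every $\ell\le1$.

Decompose $(0,t)$ into Whitney intervals, whose lengths are comparable to their distances from the endpoints. On such an interval $I'$ of length $h$, use (15) with $\ell=h^{1/q}$:
$$\int_{I'}\sqrt\Gamma\lesssim\eta(\ell^{1/3}+h\ell^{-q/2})\lesssim\eta h^{1/(3q)}.$$
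Summing gives $\int_0^t\sqrt\Gamma\le C\eta T_0^{1/(3q)}\le\eta$ for small $T_0$. By continuity this bound and (16) hold on all of $[0,T_0]$, which proves the proposition. ∎

### 4.3. Proof of Theorem C

Suppose $\mathcal V_x\le-\delta<0$ on $[0,\infty)$. Constants may now depend on $u$. Mass is conserved, so after scaling we may assume $\mu\le1$ for all time. By (b), inequality (15) holds with $\ell=1$ and $B=C$. Applying it on unit time intervals gives
$$\int_0^T\sqrt\Gamma\le CT\qquad(T\ge1).\tag{17}$$

Apply Proposition 5 to $u_R$ with $\ell=1$, and scale back. This gives $X_0=(1-\zeta_0(x/R)^2)x$ and a field $Y$. The mass of $u_R$ tends to zero, so (b) implies $\|Y\|_\infty=o(R)$ as $R\to\infty$, uniformly in $t$ and $r_0$.

By (14) and (4), up to errors that vanish in $L^1_{\rm loc}(dt)$ as $r_0\to0$, we have both
$$M'\le-c_0\Gamma+CE_++C_\varepsilon R^{-2}\quad\text{and}\quad M'\le-\delta+C\varepsilon\Gamma+C_\varepsilon R^{-2}+C\int_{|x|\ge R}\rho^{\sigma+1}.$$
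Choose $\Gamma_1$ with $c_0\Gamma_1\ge CE_++\delta$, and then $\varepsilon$ with $C\varepsilon\Gamma_1\le\delta/4$.

Put $R=LT$. By (17) and the continuity equation, $\int_{|x|\ge R}\rho\le o(1)+C/L$ on $[0,T]$ as $T\to\infty$. By interpolation between $L^2$ and $L^{2N/(N-2)}$, we can fix $L$ so that the last term in the second bound is at most $\delta/8$ whenever $\Gamma\le\Gamma_1$ and $T$ is large. Using the first bound when $\Gamma\ge\Gamma_1$, we get $M'\le-\delta/2$ on $[0,T]$, up to the same errors.

Let $\phi\ge0$ satisfy $\nabla\phi=X_0$ and $\phi(0)=0$, and put $z=\int\phi\rho$. Dominated convergence gives $z(0)=o(R^2)$ and $M(0)=o(R)$. Moreover $z'\le M+o(R)\sqrt\Gamma$. Integrating, letting $r_0\to0$ and using (17), we reach the contradiction
$$0\le z(T)\le o(T^2)-\delta T^2/4.$$

For the last assertion, the sharp Gagliardo–Nirenberg inequality shows in the usual way that the gradient condition persists in time. Since $\mathcal V_x=4N\sigma E-2(N\sigma-2)\|\nabla u\|_2^2$ and $\mathcal V_x(W)=0$,
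$$\|u_0\|_2^{2\gamma}\,\mathcal V_x(u(t))\le4N\sigma\big(\|u_0\|_2^{2\gamma}E(u_0)-\|W\|_2^{2\gamma}E(W)\big)<0.$$
So the first assertion applies. ∎

## 5. The range $\sigma\le2/(N-1)$

The following lemma is a variational form, on an interval, of the projection and logarithmic averaging construction of [Y, LY].

Let $\varrho\ge0$ be supported in $[-1,1]$ with $\sqrt\varrho\in H^1(\mathbb R)$. For $A,L>0$ define
$$\mathcal Z_A(\varrho)=\frac1L\int_A^{Ae^L}\min_\phi\Big\{\int\phi\varrho+\frac1{2s}\int(\phi')^2\Big\}\frac{ds}s.$$
The minimum is over $\phi\in H^1_0(-2,2)$ with $\phi''\le1$. Let $\phi_s$ be the minimizer, and let $\phi=L^{-1}\int_A^{Ae^L}\phi_s\,ds/s$.

**Lemma 6.** *If $Ae^L\int\varrho\le1/4$, then $\phi\in H^3$ and:*

1. *$\mathcal Z_A(\tilde\varrho)\le\mathcal Z_A(\varrho)+\int\phi(\tilde\varrho-\varrho)$ for all $\tilde\varrho$, and $|\mathcal Z_A(\varrho)|\lesssim Ae^L(\int\varrho)^2$.*
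2. *$0\le\phi''\le1$, $\phi''=1$ where $A\varrho>1$, and $\int\phi''\le Ae^L\int\varrho$.*
3. *$\int|\phi'''\varrho'|\lesssim L^{-1}\int(\varrho')^2/\varrho$.*
4. *If $Ae^L\varrho\le1$, then $\|\phi\|_{H^3}\lesssim Ae^L\|\varrho\|_{H^1}$.*

*Proof.* Part 1 follows from the definition. Let $w\in H_0^1\cap W^{2,\infty}(-2,2)$ solve the obstacle problem
$$w\ge0,\qquad w''+s\varrho\le1,\qquad w''+s\varrho=1\ \text{ on }\{w>0\}.$$
Then $\phi_s''=w''+s\varrho$. Indeed, for this choice the first variation towards any admissible $\tilde\phi$ is $s^{-1}\langle w,1-\tilde\phi''\rangle\ge0$.

Let $\mathcal N(x)\ge\varrho(x)$ be the supremum of the averages of $\varrho$ against tent functions with apex at $x$, not necessarily symmetric. Up to normalization, these tents are the Dirichlet Green functions of intervals containing $x$. We claim that $\{w>0\}=\{s\mathcal N>1\}$.

If $w(x)>0$, use the Green function of the component of $\{w>0\}$ containing $x$. Conversely, a tent on which $s\varrho$ has average above one meets $[-1,1]$ and has base shorter than $2s\int\varrho\le1/2$. Its base lies in $(-2,2)$, so the maximum principle gives $w(x)>0$. This proves the claim, and shows that $w$ vanishes near $\pm2$. Thus
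$$\phi_s''=\mathbf 1_{s\mathcal N>1}+s\varrho\,\mathbf 1_{s\mathcal N\le1},\qquad\int\phi_s''=s\int\varrho.$$
Parts 2 and 4 follow.

After averaging in $s$, $\phi''$ is a Lipschitz function of $(\mathcal N,\varrho)$, and differentiation gives
$$|\phi'''|\le\frac{|\mathcal N'|+|\varrho'|}{L\,\mathcal N}.$$
Each tent average is a convolution. Hence $|\mathcal N'|\le\mathcal M(\varrho')$ and $|\mathcal N'|\le\mathcal N\,\mathcal M_\varrho(\varrho'/\varrho)$, where $\mathcal M$ and $\mathcal M_\varrho$ are the uncentered maximal operators for $dx$ and $\varrho\,dx$. On the line these are bounded on the respective $L^2$ spaces with absolute constants. The first bound gives $\phi\in H^3$, and the second gives part 3. ∎

**Proposition 7.** *For every $\gamma>0$ there are $\mu_0,C_\gamma>0$ such that any solution with $\mu\le\mu_0$ admits a continuous function $Z(t)$ with*
$$|Z|\le\gamma\mu,\qquad Z''\le-c_0\Gamma+CE_++C_\gamma\mu\quad\text{in distributions}.$$

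*Proof.* Take $\varepsilon=\varepsilon_0$. Let $\phi_0\in C_c^\infty$ satisfy $\nabla\phi_0=X_0$. Since $|\phi_0|\lesssim\ell^2$, we can fix $\ell$ so that $|\int\phi_0\rho|\le\gamma\mu/2$. Implicit constants below may depend on $\ell$.

*The case $\sigma\le2/N$.* Take $Z=\int\phi_0\rho$, $Y=0$ and $D=\kappa\zeta^2$. The Gagliardo–Nirenberg inequality on cubes gives
$$\mathcal R\lesssim\sum_n\langle n\rangle^{-b}m_n^\sigma(e_n+m_n)\lesssim\mu^\sigma(\Gamma+\mu).$$
Lemma 3 gives the result for small $\mu_0$.

*The case $2/N<\sigma\le2/(N-1)$.* Choose $0\le\psi\in C_c^\infty(\square_0)$ with $\sum_n\psi(x-n)^2=1$, and put $\psi_n=\zeta\psi(\cdot-n)$. Let $\varrho_{nj}$ be the marginal of $|\psi_nu|^2$ in the variable $x_j-n_j$. Then
$$\int\varrho_{nj}\le m_n,\qquad\|\varrho_{nj}\|_{H^1}+\int(\varrho_{nj}')^2/\varrho_{nj}\lesssim e_n+m_n.$$
We shall choose $A$ and $L$ large, and then $\mu_0$ small. Put $A_n=A\langle n\rangle^{-b/\sigma}$ and
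$$Z=\int\phi_0\rho+\sum_n\sum_{j=1}^N\mathcal Z_{A_n}(\varrho_{nj}).$$
Since $\sigma\le1$, (2) gives $\sum_nA_nm_n^2\lesssim A\mu^2$. So $Z$ is continuous, and $|Z|\le\gamma\mu$ for small $\mu_0$.

Fix a time $t_0$, and let $\phi_{nj}$ be the functions given by Lemma 6 at that time. Set
$$\Phi=\sum_{n,j}\psi_n^2\,\phi_{nj}(x_j-n_j),\qquad Y=\nabla\Phi,\qquad z(t)=\int(\phi_0+\Phi)\rho(t).$$
By part 1 of Lemma 6, $Z-z$ has a maximum at $t_0$.

Part 4 applies to all but finitely many $n$, and gives $\|\phi_{nj}\|_{H^3}\lesssim A_ne^L(e_n+m_n)(t_0)$ for those $n$. Lemma 1 applies to each summand by approximation in $H^3$, and the resulting series converges locally uniformly in time. Thus $z\in C^2$ and $z''=\mathcal V_{X_0+Y}$.

By part 2, $|\phi_{nj}|+|\phi_{nj}'|\lesssim Ae^L\mu$. Hence $|Y|\lesssim Ae^L\mu$, and, up to an error $O(Ae^L\mu)$, the matrix $\nabla Y$ is diagonal with entries $\sum_n\psi_n^2\phi_{nj}''$. So (3) holds for small $\mu_0$, with
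$$D=\sigma\sum_{n,j}\psi_n^2\,\mathbf 1_{\{A_n\varrho_{nj}\le1\}}.$$

We estimate $\mathcal R$ at time $t_0$. After one integration by parts, the $(n,j)$ term of $\int\nabla\Delta\Phi\cdot\nabla\rho$ equals $\int\phi_{nj}'''\varrho_{nj}'$ up to an error bounded by
$$C\int_{\square_n}(|\phi_{nj}|+|\phi_{nj}'|+|\phi_{nj}''|)(\rho+|\nabla\rho|)\lesssim\|\phi_{nj}\|_{H^2}(e_n+m_n).$$
Here we used the trace inequality on slices.

In the term containing $D$, use $\psi_n^2\le\delta\mathbf 1_{\square_n}+C_\delta\psi_n^{2\sigma+2}$. Fix $\delta$ so that the first part contributes at most $c_0\Gamma/2$ in total. Since $\sigma\le2/(N-1)$, the Gagliardo–Nirenberg inequality on slices bounds the second part by a multiple of
$$\langle n\rangle^{-b}\int_{\{A_n\varrho_{nj}\le1\}}|\psi_nu|^{2\sigma+2}\lesssim\langle n\rangle^{-b}\min(A_n^{-1},\|\varrho_{nj}\|_\infty)^\sigma(e_n+m_n).$$

If $m_n\le e_n$, parts 2 and 3 bound these $(n,j)$ terms by
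$$C\big(L^{-1}+(Ae^L\mu)^{1/2}+A^{-\sigma}\big)e_n.$$
If $e_n<m_n$, part 4 applies for small $\mu_0$ and bounds them by
$$C\big(A_ne^Lm_n^2+\langle n\rangle^{-b}m_n^{\sigma+1}\big).$$
Summing and using (2), we get $\mathcal R\le c_0\Gamma+\mu$ for suitable $A,L,\mu_0$.

By Lemma 3, $z''(t_0)\le(-c_0\Gamma+CE_++C_\gamma\mu)(t_0)$. Since $Z-z$ is maximal at $t_0$, the upper symmetric second derivative of $Z$ satisfies the same bound. This holds at every $t_0$, and the right side is continuous. Schwarz's concavity criterion gives the distributional inequality. ∎

*Proof of Proposition 4 for $\sigma\le2/(N-1)$.* Suppose $t\le T_0$ and $m:=\sup_{[0,t]}\mu\le\mu_0$. Let
$$\mathcal G=\int_0^t\min(s,t-s)\,\Gamma(s)\,ds.$$
Integrating $Z''$ against $\min(s,t-s)$ gives $Z(0)-2Z(t/2)+Z(t)$. Hence Proposition 7 yields
$$c_0\mathcal G\le4\gamma m+t^2(CE_++C_\gamma m).\tag{18}$$

With $\psi$ as above, let $v(s)=\big(\int\psi(x-n)^2\rho(s)\big)_n\in\ell^{p/2}$. Each weight $\psi(x-n)^2$ is constant near the origin. By Lemma 1 and (2),
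$$\|v\|\sim\mu,\qquad\|v'\|\lesssim\sqrt{\mu\Gamma},\qquad\|v''\|\lesssim\Gamma+\mu,$$
with constants independent of $\gamma$.

Choose $s_0\in[t/3,2t/3]$ with $t^2\Gamma(s_0)\le9\mathcal G$. Then
$$\int_0^t\|v'\|\le t\|v'(s_0)\|+2\int_0^t\min(s,t-s)\|v''(s)\|\,ds\lesssim\sqrt{m\mathcal G}+\mathcal G+t^2m.$$
Therefore $m\lesssim\mu(0)+\mathcal G+t^2m$.

Insert (18), and choose first $\gamma$ and then $T_0$ small. We obtain $m+\mathcal G\lesssim\mu(0)+E_+\lesssim\eta^2$. For small $\eta_0$, continuity extends this bound to $t=T_0$. Finally, $\inf_{[0,T_0]}\Gamma\le9\mathcal G/T_0^2\lesssim\eta^2$. ∎
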